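\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,mathrsfs,esint,enumerate}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\rr}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator*{\osc}{osc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The Frobenius theorem for Sobolev distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an involutive distribution of $k$-planes of class $W^{1,p}$, with $p>k\geq 2$, has an integral manifold through almost every point. Neither continuity nor any bound on divergences is assumed. The exponent is sharp: there are continuous involutive distributions of class $W^{1,k}$ with no integral manifold at all. Moreover, the exceptional null set cannot be removed for any finite $p$. The proof combines a commutator estimate of DiPerna--Lions type with a Newton scheme and a stopping-time argument.
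\end{abstract}
\maketitle

\section{Introduction}
In this paper, we determine the Sobolev exponents for which the Frobenius theorem holds. We study the \emph{Pfaffian system}
\begin{equation}\label{eq_system}
\begin{cases}
Du(x)=a(x,u(x)) & \qquad\text{for $x$ near $x_0\in\rr^k$}\\
u(x_0)=z_0\in\rr^m
\end{cases}
\end{equation}
and its geometric form, which asks for $k$-dimensional submanifolds $S$ of $\rr^n$, $n=k+m$, such that
\begin{equation}\label{eq_tangent}
T_PS=\mathcal D(P)\qquad\text{for every $P\in S$.}
\end{equation}
Here $k\geq2$, and the distribution of $k$-planes $\mathcal D$ is subject to two assumptions:
\begin{itemize}
\item[(i)] \emph{Sobolev regularity}: $\mathcal D$ is a map of class $W^{1,p}_{\mathrm{loc}}$ into the Grassmannian;
\item[(ii)] \emph{involutivity}: the bracket of any two sections of $\mathcal D$ lies in $\mathcal D$ almost everywhere.
\end{itemize}
For smooth distributions, (ii) is equivalent to the existence of a solution to \eqref{eq_tangent} through every point. This classical fact was extended to Lipschitz distributions in \cite{Simic,Rampazzo} and to log-Lipschitz ones in \cite{Yao}. For continuous distributions, sufficient conditions were given in \cite{Hartman,LTW}. They involve uniform control of exterior derivatives, or of smooth approximations, which does not follow from (i) and (ii). When $a(x,z)$ is linear in $z$, the system \eqref{eq_system} was solved in \cite{Mardare} for coefficients in $L^p$, $p>k$.

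\medskip
For a single Sobolev vector field, the theory of \cite{DL,Ambrosio} provides a flow defined almost everywhere, and it is natural to ask for a Frobenius theorem in the same class. A step in this direction was made in \cite{CT}, where commuting flows are characterized by the vanishing of the bracket together with a regularity condition on the flows themselves. These results require bounds on the divergence, which prevent trajectories from concentrating. A Sobolev distribution comes with no frame satisfying such bounds, and its leaves may merge. To our knowledge, it was not known for any finite $p$ whether (i) and (ii) imply the existence of integral manifolds.

\medskip
We show that the answer is decided by the rank $k$, whatever the ambient dimension.
\begin{itemize}
\item If $p>k$, almost every point lies on an integral manifold of class $W^{2,p}$. These manifolds form countably many Lipschitz laminations and are unique within a natural class. If also $p>n-k$, they are unique among all integral manifolds (Theorem \ref{thm_main}).
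\item For \eqref{eq_system}, existence almost everywhere holds as soon as $a$ and $\nabla_za$ belong to $L^p_{\mathrm{loc}}$, $p>k$, and the system is involutive. No regularity in $x$ is needed (Theorem \ref{thm_pfaff}).
\item There is a continuous involutive distribution of class $W^{1,k}$ with no integral manifold (Theorem \ref{thm_critical}).
\item There is an involutive distribution, of class $W^{1,p}$ for all $p<\infty$, with no integral manifold through the origin (Theorem \ref{thm_point}). Thus Peano's existence theorem has no analogue for $k\geq2$, even for distributions that are H\"older continuous of every order below $1$.
\end{itemize}

\medskip
The existence proof does not use flows. We mollify $a$ in the variable $z$. The mollified system is no longer involutive, but the compatibility condition reduces its curvature $F(a_\eps)$ to a \emph{commutator} of the kind introduced in \cite{DL}. This gives
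\begin{equation}\label{eq_intro_comm}
|F(a_\eps)|\leq C\eps\,G_\eps^2,
\end{equation}
where $G_\eps$ is a maximal function of $\nabla_z a$ truncated at scale $\eps$. By \eqref{eq_intro_comm}, a graph which solves the system up to an error of order $\eps$ can be corrected to one with half the error, provided that $G_\eps$ is small in $L^p$ \emph{along the graph}. The same smallness keeps different graphs apart, by Morrey's inequality. This separation takes the place of a divergence bound: it allows us to integrate over the family of graphs, and to conclude that the smallness fails only for a few of them.

\medskip
We now describe the contents of the paper. Section \ref{sec_prelim} fixes the definitions and collects three facts on Sobolev functions. Section \ref{sec_reg} is devoted to \eqref{eq_intro_comm}. Since a discontinuous distribution need not be a graph on any open set, we prove the estimate in a form that allows for a truncation in the Grassmannian.

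\medskip
In Section \ref{sec_leaves}, we construct approximate leaves $u^\zeta_j$ with $u_j^\zeta(0)=\zeta$ at the scales $\eps_j=2^{-j}$. We use a Newton scheme with smoothing, in the spirit of Nash and Moser, and stop it when the maximal function becomes too large. Up to the stopping time,
\begin{equation*}
\tfrac12\left(|\zeta-\zeta'|+\eps_j\right)\leq|u_j^\zeta-u_j^{\zeta'}|+\eps_j\leq2\left(|\zeta-\zeta'|+\eps_j\right).
\end{equation*}
This is a version in several variables of the logarithmic estimate of \cite{CDL}. A covering argument then bounds the measure of the initial values for which the scheme stops.

\medskip
In Section \ref{sec_main}, we pass to the limit and prove the positive results. Uniqueness for $p>n-k$ follows the idea, due to \cite{CC}, of using a Lipschitz estimate that involves the maximal function at only one of the two points.

\medskip
Section \ref{sec_examples} contains the counterexamples. Both are built from a block in which an interval of leaves collapses over a thin set and has nontrivial holonomy around it.

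\section{Preliminaries}\label{sec_prelim}
\subsection{Main notation}
Throughout, $k\geq2$, $m\geq1$, $n=k+m$, and $\Om\subseteq\rr^n$ is open. Points are written $P=(x,z)\in\rr^k\times\rr^m$, and $\partial_i=\partial_{x_i}$. We denote by $B^l_r$ the open ball of radius $r$ about the origin of $\rr^l$, and set
\begin{equation*}
B\coloneqq B^k_1,\qquad Q\coloneqq B\times B^m_{10},\qquad\|\cdot\|_q\coloneqq\|\cdot\|_{L^q(B)}.
\end{equation*}
A matrix $A\in\rr^{m\times k}$ with columns $A_i$ is identified with the $\rr^m$-valued form $\sum_iA_i\,dx_i$. Measurable functions are given by fixed Borel representatives.

Until the end of Section \ref{sec_main}, an exponent $p\in(k,\infty)$ is fixed, and $C$ denotes constants depending only on $n$ and $p$. Functions of class $W^{1,p}$ on a ball of $\rr^k$ are identified with their continuous representatives.

\subsection{Pfaffian systems}
Let $a\in L^p_{\mathrm{loc}}(\Om;\rr^{m\times k})$ satisfy $\nabla_za\in L^p_{\mathrm{loc}}$. Its \emph{curvature} is defined, in the sense of distributions, by
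\begin{equation*}
F_{ij}(a)\coloneqq\partial_ia_j-\partial_ja_i+(\nabla_za_j)a_i-(\nabla_za_i)a_j,\qquad i,j=1,\dots,k.
\end{equation*}
We call $a$ \emph{involutive} if $F(a)=0$. A \emph{solution} on a ball $U\subseteq\rr^k$ is a map $u\in W^{1,p}(U;\rr^m)$ whose graph lies in $\Om$ and such that $Du=a(\cdot,u)$ a.e.\ in $U$.

\subsection{Sobolev distributions}
Let $\Gr$ be the manifold of orthogonal projections of $\rr^n$ of rank $k$. A \emph{distribution of class $W^{1,p}$} is a map $\Pi\in W^{1,p}_{\mathrm{loc}}(\Om;\Gr)$; the plane $\mathcal D(P)$ is the range of $\Pi(P)$. A \emph{section} is a vector field $X\in W^{1,p}_{\mathrm{loc}}\cap L^\infty_{\mathrm{loc}}$ with $\Pi X=X$. The distribution is \emph{involutive} if $\Pi[X,Y]=[X,Y]$ a.e.\ for all sections $X,Y$.

Suppose that $\mathcal D$ is the graph of some $a\in W^{1,p}_{\mathrm{loc}}\cap L^\infty_{\mathrm{loc}}$. Then the fields $X_i\coloneqq\partial_i+a_i\cdot\nabla_z$ generate the sections, and $[X_i,X_j]=(0,F_{ij}(a))$. By the Leibniz rule, the two notions of involutivity agree. These definitions also make sense for $p=k$.

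At a Lebesgue point $P$ of $\Pi$, we write $\Pi^*(P)$ for the Lebesgue value. An \emph{integral manifold} is a nonempty $k$-dimensional $C^1$ submanifold $S\subseteq\Om$ such that \emph{every} $P\in S$ is a Lebesgue point of $\Pi$ and $T_PS$ is the range of $\Pi^*(P)$. For continuous $\Pi$, this is the usual notion. Set
\begin{equation*}
\mathcal M(P)\coloneqq\sup\left\{\fint_{B(P,r)}|\nabla\Pi|\ :\ 0<r<\min\{1,\tfrac12\operatorname{dist}(P,\partial\Om)\}\right\},
\end{equation*}
so that $\mathcal M\in L^p_{\mathrm{loc}}(\Om)$. We call $S$ \emph{regular} if $\mathcal M\in L^p_{\mathrm{loc}}(S)$ with respect to the area measure. We shall use the standard consequence of the Poincar\'e inequality
\begin{equation}\label{eq_LL}
|\Pi^*(P)-\Pi^*(P')|\leq C|P-P'|\left(\mathcal M(P)+\mathcal M(P')\right),
\end{equation}
valid for all Lebesgue points $P,P'$ in a small neighborhood of any given point of $\Om$.

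Let $\Pi_0$ be the projection onto $\rr^k\times\{0\}$. By cutting off the graph chart of $\Gr$ at $\Pi_0$, we fix Lipschitz maps $\Psi:\Gr\to\{A\in\rr^{m\times k}:|A|\leq1\}$ and $\Theta:\Gr\to[0,1]$, both vanishing at $\Pi_0$, such that
\begin{equation}\label{eq_chart}
\Theta(\Pi)<1\quad\Longrightarrow\quad\text{the range of $\Pi$ is the graph of $\Psi(\Pi)$.}
\end{equation}

\subsection{Laminations}
A \emph{lamination} consists of a ball $U\subseteq\rr^k$, a compact set $Z\subseteq\rr^m$ and maps $u^\zeta\in W^{1,p}(U;\rr^m)$, $\zeta\in Z$, such that
\begin{equation}\label{eq_lamination}
\tfrac12|\zeta-\zeta'|\leq|u^\zeta(x)-u^{\zeta'}(x)|\leq2|\zeta-\zeta'|\qquad\text{for all $x\in U$ and $\zeta,\zeta'\in Z$.}
\end{equation}
The graphs of the maps $u^\zeta$ are its \emph{plaques}, and we identify the lamination with their union $L$. By \eqref{eq_lamination} and Fubini's theorem,
\begin{equation}\label{eq_fubini}
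2^{-m}\int_L\varphi\leq\int_Z\int_U\varphi(x,u^\zeta(x))\,dx\,d\zeta\leq2^m\int_L\varphi\qquad\text{for every Borel function $\varphi\geq0$.}
\end{equation}
Hence a property that holds a.e.\ in $L$ holds a.e.\ on almost every plaque, and a null set of plaques covers a null subset of $\rr^n$.

\subsection{Three facts on Sobolev functions}
The first one is proved in \cite[Section 4]{IL}.
\begin{lemma}\label{lem_homotopy}
There is a linear operator $T$, mapping $l$-forms on $B$ to $(l-1)$-forms, which is bounded from $L^q(B)$ to $W^{1,q}(B)$ for every $q\in(1,\infty)$. If $\omega$ is a $1$-form with $\omega,d\omega\in L^q(B)$, then $\omega=dT\omega+Td\omega$.
\end{lemma}
Since $p>k\geq2$, we have $p/2>1$, $W^{1,p}(B)\subseteq L^\infty(B)$ and $W^{1,p/2}(B)\subseteq L^p(B)$. Therefore, for $1$-forms,
\begin{equation}\label{eq_T}
\|T\omega\|_\infty+\|dT\omega\|_p\leq C\|\omega\|_p,\qquad\|\omega-dT\omega\|_p\leq C\|d\omega\|_{p/2}.
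\end{equation}

\begin{lemma}\label{lem_chain}
Let $b\in L^p(B;C^1(\overline{B^m_3}))$, and let $u\in W^{1,p}(B;\rr^m)$ satisfy $|u|\leq2$.
\begin{enumerate}[(i)]
\item If $\nabla_xb\in L^p(B;C(\overline{B^m_3}))$, then $\nabla[b(\cdot,u)]=\nabla_xb(\cdot,u)+\nabla_zb(\cdot,u)Du$.
\item If $b$ takes values in $\rr^{m\times k}$ and $F(b)\in L^{p/2}(B;C(\overline{B^m_3}))$, then $e\coloneqq Du-b(\cdot,u)$ satisfies
\begin{equation}\label{eq_curl}
\partial_ie_j-\partial_je_i=-F_{ij}(b)(\cdot,u)-\nabla_zb_j(\cdot,u)\,e_i+\nabla_zb_i(\cdot,u)\,e_j.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
If $b$ is of class $C^1$, both claims follow from the chain rule, with $\partial_iu=b_i(\cdot,u)+e_i$ in (ii). In general, mollify $b$ in $x$. The approximations converge to $b$ in $L^p_{\mathrm{loc}}(B;C^1)$. In (i), their $x$-gradients converge in $L^p_{\mathrm{loc}}(B;C)$. In (ii), the functions $\partial_ib_j-\partial_jb_i$ belong to $L^{p/2}(B;C)$, so their mollifications converge locally in that space. Hence every term passes to the limit in the sense of distributions.
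\end{proof}

\begin{lemma}\label{lem_log}
Let $U\subseteq\rr^k$ be a ball of radius $r$, and let $v\in W^{1,p}(U;\rr^m)$, $h\in L^p(U)$, $\eps>0$. If $|Dv|\leq h\,(|v|+\eps)$ a.e., then
\begin{equation*}
\osc_U\,\log(|v|+\eps)\leq Cr^{1-k/p}\|h\|_{L^p(U)}.
\end{equation*}
In particular, if $|Dv|\leq h|v|$ a.e.\ and $v$ vanishes at one point, then $v\equiv0$.
\end{lemma}
\begin{proof}
We have $|\nabla\log(|v|+\eps)|\leq h$, so the estimate is Morrey's inequality. For the last claim, let $\eps\searrow0$.
\end{proof}

\section{Regularization of involutive systems}\label{sec_reg}
In this section and the next, $a\in L^p(Q;\rr^{m\times k})$ satisfies one of the following assumptions.
\begin{itemize}
\item[(H1)] $\nabla_za\in L^p(Q)$ and $F(a)=0$. In this case, we set $\theta\coloneqq0$ and $w\coloneqq|\nabla_za|$.
\item[(H2)] $a\in W^{1,p}(Q)$, $|a|\leq1$, and $F(a)=0$ a.e.\ on $\{\theta<1\}$ for some $\theta\in W^{1,p}(Q;[0,1])$. In this case, we set $w\coloneqq|\nabla a|+|\nabla\theta|$.
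\end{itemize}
The first will be used for Pfaffian systems and the second for distributions. In both cases,
\begin{equation}\label{eq_defect}
|F(a)|\leq Cw\,\mathbf 1_{\{\theta=1\}}.
\end{equation}
We extend $w$ by zero to $B\times\rr^m$ and define
\begin{gather*}
\eta\coloneqq\|a\|_{L^p(Q)}+\|\theta\|_{L^p(Q)}+\|w\|_{L^p(Q)},\\
G_\eps(x,z)\coloneqq\sup_{r\geq\eps}\left(\fint_{z+B^m_r}w(x,y)^2\,dy\right)^{1/2},\qquad G\coloneqq\sup_{\eps>0}G_\eps.
\end{gather*}
For a.e.\ $x$, the function $G_\eps(x,\cdot)$ is lower semicontinuous. Since $p>2$, the maximal theorem in $\rr^m$ gives
\begin{equation}\label{eq_maximal}
\|G\|_{L^p(B\times\rr^m)}\leq C\eta.
\end{equation}
If $|z-z'|\leq4\eps$ and $r\geq\eps/2$, then $z'+B^m_r\subseteq z+B^m_{9r}$. Hence, with $K\coloneqq3^m$,
\begin{equation}\label{eq_doubling}
G_\eps(x,z')\leq G_{\eps/2}(x,z')\leq KG_\eps(x,z)\qquad\text{whenever $|z-z'|\leq4\eps$.}
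\end{equation}
Fix $\varrho\in C^\infty_c(B^m_1)$ with $\varrho\geq0$ and $\int\varrho=1$. For $0<\eps\leq6$ and $|z|\leq3$, we set
\begin{equation*}
f_\eps(x,z)\coloneqq\int_{\rr^m}\varrho(y)f(x,z-\eps y)\,dy.
\end{equation*}
The estimates below hold for a.e.\ $x\in B$, which we omit from the notation, and for \emph{all} $z,z'\in\overline{B^m_3}$ and $\eps\in(0,6]$.

\begin{lemma}
Let $f\in\{a,\theta\}$. Then
\begin{gather}
|\nabla_za_\eps|+|\nabla\theta_\eps|\leq CG_\eps,\qquad|\nabla_z\theta_\eps|\leq C/\eps,\label{eq_grad}\\
\left(\fint_{z+B^m_\eps}|f-f_\eps(z)|^2\right)^{1/2}+\sup_{\eps/2\leq t\leq\eps}|f_t(z)-f_\eps(z)|\leq C\eps\,G_\eps(z),\label{eq_poincare}\\
|f_\eps(z)-f_\eps(z')|\leq C|z-z'|\left(G_\eps(z)+G_\eps(z')\right).\label{eq_lusin}
\end{gather}
\end{lemma}
\begin{proof}
The bounds \eqref{eq_grad} follow from the definitions and from $0\leq\theta\leq1$. The first term in \eqref{eq_poincare} is estimated by the Poincar\'e inequality, and it controls the second one.

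Set $r=|z-z'|$. If $r\leq\eps$, then \eqref{eq_lusin} follows from \eqref{eq_grad} and \eqref{eq_doubling}. If $r>\eps$, summing \eqref{eq_poincare} over dyadic scales gives $|f_\eps(z)-f_r(z)|\leq CrG_\eps(z)$, and likewise at $z'$. It remains to apply the first case to $f_r$, recalling that $G_r\leq G_\eps$.
\end{proof}

\begin{proposition}\label{prop_commutator}
We have $F(a_\eps)\in L^{p/2}(B;C(\overline{B^m_3}))$, and
\begin{equation}\label{eq_commutator}
|F(a_\eps)|\leq C\eps\,G_\eps^2\qquad\text{wherever $\theta_\eps\leq\tfrac12$.}
\end{equation}
\end{proposition}
\begin{proof}
The linear terms of $F$ commute with the mollification. Therefore
\begin{equation*}
F_{ij}(a_\eps)=\left(F_{ij}(a)\right)_\eps+\mathscr C_{ij}-\mathscr C_{ji},\qquad\mathscr C_{ij}(z)\coloneqq\int_{\rr^m}\varrho(y)\,\nabla_za_j(z-\eps y)\left[(a_i)_\eps(z)-a_i(z-\eps y)\right]dy.
\end{equation*}
The first claim follows from this identity and H\"older's inequality. By the Cauchy--Schwarz inequality and \eqref{eq_poincare}, $|\mathscr C_{ij}|\leq C\eps G_\eps^2$. If $\theta_\eps(z)\leq\frac12$, then $\mathbf 1_{\{\theta=1\}}\leq2|\theta-\theta_\eps(z)|$. So \eqref{eq_defect} and \eqref{eq_poincare} give
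\begin{equation*}
\left|\left(F(a)\right)_\eps(z)\right|\leq C\fint_{z+B^m_\eps}w\,|\theta-\theta_\eps(z)|\leq C\eps\,G_\eps(z)^2.\qedhere
\end{equation*}
\end{proof}

\section{Approximate leaves}\label{sec_leaves}
Set $\eps_j\coloneqq2^{-j}$. In this section, the subscript $j$ refers to the step of the construction. To a map $u_j\in W^{1,p}(B;\rr^m)$ with $|u_j|\leq2$ we associate
\begin{equation*}
E_j\coloneqq Du_j-a_{\eps_j}(\cdot,u_j),\qquad\mu_j\coloneqq\|G_{\eps_j}(\cdot,u_j)\|_p.
\end{equation*}

\subsection{The iteration}
\begin{proposition}\label{prop_iteration}
For every sufficiently small $\delta>0$ there is $\eta_0>0$ such that the following holds if $\eta\leq\eta_0$. For each $\zeta\in\overline{B^m_1}$ there are $J=J(\zeta)\in\{1,2,\dots,\infty\}$ and maps $u_j=u_j^\zeta$, defined for the integers $0\leq j\leq J$, with $u_0\equiv\zeta$ and
\begin{enumerate}[(i)]
\item $u_j(0)=\zeta$, $\|E_j\|_p\leq\delta\eps_j$ and $\mu_j\leq K\delta$;
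\item if $j<J$, then $\mu_j\leq\delta$, $\theta_{\eps_{j+1}}(\cdot,u_j)\leq\frac12$ a.e., and $\|u_{j+1}-u_j\|_\infty+\|Du_{j+1}-Du_j\|_p\leq\eps_{j+1}$;
\item if $J<\infty$, then $\mu_J>\delta$.
\end{enumerate}
Moreover, the set $Z\coloneqq\{\zeta:J(\zeta)=\infty\}$ is compact.
\end{proposition}
\begin{proof}
By H\"older's inequality in $z$, the map $u_0\equiv\zeta$ satisfies
\begin{equation*}
\|E_0\|_p+\mu_0+\|\theta_{\eps_0}(\cdot,\zeta)\|_p\leq C\eta,
\end{equation*}
which is at most $\delta$ if $\eta_0$ is small. Suppose that $u_0,\dots,u_j$ have been constructed. If $\mu_j>\delta$, we set $J=j$ and stop. Assume then that $\mu_j\leq\delta$, and write $\eps=\eps_j$. The constants below do not depend on $j$ or $\delta$.

We first check that $\psi\coloneqq\theta_{\eps/2}(\cdot,u_j)\leq\frac12$. Only (H2) needs an argument. In that case $|Du_j|\leq1+|E_j|$, so Lemma \ref{lem_chain}, \eqref{eq_grad} and \eqref{eq_doubling} give
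\begin{equation*}
\|\nabla\psi\|_p\leq C\mu_j+C\eps^{-1}\|E_j\|_p\leq C\delta.
\end{equation*}
We pass from $\theta_{\eps_0}(\cdot,u_0)$ to $\psi$ by changing the scale and the graph in turn. By \eqref{eq_poincare}, \eqref{eq_lusin} and \eqref{eq_doubling},
\begin{equation*}
\|\psi\|_p\leq\delta+C\sum_{l=0}^j\eps_l\mu_l\leq C\delta.
\end{equation*}
Morrey's inequality yields $\|\psi\|_\infty\leq C\delta\leq\frac12$ for small $\delta$.

Now set $b\coloneqq a_{\eps/2}$ and $e\coloneqq Du_j-b(\cdot,u_j)$. By \eqref{eq_poincare},
\begin{equation}\label{eq_e}
\|e\|_p\leq\|E_j\|_p+C\eps\mu_j\leq C\delta\eps.
\end{equation}
Since $\psi\leq\frac12$, the estimate \eqref{eq_commutator} for $F(b)$ holds along the graph of $u_j$. Together with \eqref{eq_curl}, \eqref{eq_grad} and \eqref{eq_doubling}, it gives
\begin{equation}\label{eq_de}
\|de\|_{p/2}\leq C\eps\mu_j^2+C\mu_j\|e\|_p\leq C\delta^2\eps.
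\end{equation}
Define
\begin{equation*}
\varphi\coloneqq Te-(Te)(0),\qquad u_{j+1}\coloneqq u_j-\varphi.
\end{equation*}
By \eqref{eq_T} and \eqref{eq_e}, $\|\varphi\|_\infty+\|D\varphi\|_p\leq C\delta\eps\leq\eps/2$ for small $\delta$. This proves (ii). It also gives $|u_{j+1}-\zeta|\leq1$ and, by \eqref{eq_doubling}, $\mu_{j+1}\leq K\delta$. The new error is
\begin{equation*}
E_{j+1}=(e-dTe)+\left(b(\cdot,u_j)-b(\cdot,u_{j+1})\right).
\end{equation*}
By \eqref{eq_T}, \eqref{eq_de} and \eqref{eq_lusin},
\begin{equation*}
\|E_{j+1}\|_p\leq C\delta^2\eps+C\delta\|\varphi\|_\infty\leq C\delta^2\eps\leq\delta\eps_{j+1}
\end{equation*}
for small $\delta$. This completes the inductive step.

Finally, the formula for $u_{j+1}$ shows inductively that $\zeta\mapsto u_j^\zeta\in W^{1,p}(B)$ is continuous on $\{J\geq j\}$. By Fatou's lemma, $\mu_j$ is lower semicontinuous there. Hence each set $\{J\geq j+1\}=\{J\geq j,\ \mu_j\leq\delta\}$ is closed, and so is their intersection $Z$.
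\end{proof}
We record a consequence of (ii):
\begin{equation}\label{eq_tail}
\|u_l^\zeta-u_j^\zeta\|_\infty\leq\eps_j\qquad\text{for $j\leq l\leq J(\zeta)$.}
\end{equation}

\subsection{Separation and the size of the stopping set}
\begin{lemma}\label{lem_separation}
If $\delta$ is small enough and $j\leq\min\{J(\zeta),J(\zeta')\}$, then
\begin{equation}\label{eq_separation}
\tfrac12\left(|\zeta-\zeta'|+\eps_j\right)\leq|u_j^\zeta(x)-u_j^{\zeta'}(x)|+\eps_j\leq2\left(|\zeta-\zeta'|+\eps_j\right)\qquad\text{for every $x\in B$.}
\end{equation}
\end{lemma}
\begin{proof}
Set $v=u_j^\zeta-u_j^{\zeta'}$. By \eqref{eq_lusin}, $|Dv|\leq h\,(|v|+\eps_j)$, where
\begin{equation*}
h\coloneqq CG_{\eps_j}(\cdot,u_j^\zeta)+CG_{\eps_j}(\cdot,u_j^{\zeta'})+\eps_j^{-1}\left(|E_j^\zeta|+|E_j^{\zeta'}|\right).
\end{equation*}
By Proposition \ref{prop_iteration}(i), $\|h\|_p\leq C\delta$. For small $\delta$, Lemma \ref{lem_log} shows that $\log(|v|+\eps_j)$ oscillates by at most $\log2$. Since $v(0)=\zeta-\zeta'$, the claim follows.
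\end{proof}
From now on, $\delta$ and $\eta_0$ are fixed, depending only on $n$ and $p$, so that the last two results apply.

\begin{proposition}\label{prop_measure}
If $\eta\leq\eta_0$, then $|B^m_1\setminus Z|\leq C\eta^p$.
\end{proposition}
\begin{proof}
For $\zeta\in B^m_1\setminus Z$, set $r_\zeta\coloneqq\eps_{J(\zeta)}$ and consider the tube
\begin{equation*}
N_\zeta\coloneqq\left\{(x,z)\in B\times\rr^m:|z-u^\zeta_{J(\zeta)}(x)|<r_\zeta\right\}.
\end{equation*}
By \eqref{eq_doubling}, $G_{r_\zeta}(x,u^\zeta_{J(\zeta)}(x))\leq KG(x,z)$ for $(x,z)\in N_\zeta$. Since $\mu_{J(\zeta)}>\delta$, we obtain
\begin{equation}\label{eq_tube}
r_\zeta^m\leq C\int_{N_\zeta}G^p.
\end{equation}
By Vitali's covering lemma, there is a countable set $I\subseteq B^m_1\setminus Z$ such that the balls $\zeta+B^m_{10r_\zeta}$, $\zeta\in I$, are disjoint, while the balls $\zeta+B^m_{50r_\zeta}$ cover $B^m_1\setminus Z$.

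We claim that the tubes $N_\zeta$, $\zeta\in I$, are disjoint. Let $\zeta\neq\zeta'$ be in $I$, with $j\coloneqq J(\zeta)\leq J(\zeta')$. Then $|\zeta-\zeta'|\geq10\eps_j$, so \eqref{eq_separation} gives $|u_j^\zeta-u_j^{\zeta'}|\geq4\eps_j$ on $B$. By \eqref{eq_tail},
\begin{equation*}
|u^\zeta_{J(\zeta)}-u^{\zeta'}_{J(\zeta')}|\geq3\eps_j>r_\zeta+r_{\zeta'}\qquad\text{on $B$,}
\end{equation*}
which proves the claim. Therefore, by \eqref{eq_tube} and \eqref{eq_maximal},
\begin{equation*}
|B^m_1\setminus Z|\leq C\sum_{\zeta\in I}r_\zeta^m\leq C\int_{B\times\rr^m}G^p\leq C\eta^p.\qedhere
\end{equation*}
\end{proof}

\section{Integrability of involutive systems and distributions}\label{sec_main}
\subsection{The local statement}
\begin{proposition}\label{prop_local}
There is $\eta_1=\eta_1(n,p)>0$ with the following property. Assume \textup{(H1)} or \textup{(H2)}, and $\eta\leq\eta_1$. Then there is a lamination $(u^\zeta)_{\zeta\in Z}$ over $B$, with $|u^\zeta|\leq2$ and $|Z|\geq\frac12|B^m_1|$, such that for a.e.\ $\zeta\in Z$:
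\begin{enumerate}[(i)]
\item $Du^\zeta=a(\cdot,u^\zeta)$ and $\theta(\cdot,u^\zeta)\leq\frac12$ a.e.\ in $B$;
\item if $p>m$ and $a(x,\cdot)$ is continuous for a.e.\ $x$, then any solution that agrees with $u^\zeta$ at a point of $B$ agrees with it near that point.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Z$ be as in Proposition \ref{prop_iteration}. The bound on $|Z|$ follows from Proposition \ref{prop_measure} if $\eta_1$ is small. For $\zeta\in Z$, the maps $u_j^\zeta$ converge in $W^{1,p}(B)$ to some $u^\zeta$, and \eqref{eq_separation} turns into \eqref{eq_lamination}. By \eqref{eq_tail}, \eqref{eq_lusin} and \eqref{eq_doubling},
\begin{equation*}
\|a_{\eps_j}(\cdot,u^\zeta)-a_{\eps_j}(\cdot,u_j^\zeta)\|_p+\|\theta_{\eps_{j+1}}(\cdot,u^\zeta)-\theta_{\eps_{j+1}}(\cdot,u_j^\zeta)\|_p\leq C\eps_j.
\end{equation*}
Hence $a_{\eps_j}(\cdot,u^\zeta)\to Du^\zeta$ and $\left(\theta_{\eps_j}(\cdot,u^\zeta)-\frac12\right)^+\to0$ in $L^p(B)$. On the other hand, $a_{\eps_j}\to a$ and $\theta_{\eps_j}\to\theta$ a.e.\ in $B\times B^m_3$. By \eqref{eq_fubini}, the same is true a.e.\ on almost every plaque. This proves (i).

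For (ii), fix $q\in(m,p)$ and set
\begin{equation*}
H(x,z)\coloneqq\sup_{r>0}\left(\fint_{z+B^m_r}w(x,y)^q\,dy\right)^{1/q}.
\end{equation*}
Then $H\in L^p(B\times\rr^m)$, so $H(\cdot,u^\zeta)\in L^p(B)$ for a.e.\ $\zeta\in Z$ by \eqref{eq_fubini}. For a.e.\ $x$, Morrey's inequality in $\rr^m$ gives
\begin{equation*}
|a(x,z)-a(x,z')|\leq C_q\,H(x,z)\,|z-z'|\qquad\text{for all $z,z'\in B^m_3$.}
\end{equation*}
Let $u$ be a solution with $u(x_0)=u^\zeta(x_0)$. Near $x_0$, we get $|D(u-u^\zeta)|\leq C_qH(\cdot,u^\zeta)|u-u^\zeta|$, and Lemma \ref{lem_log} applies.
\end{proof}

We pass from Proposition \ref{prop_local} to global statements by exhaustion.
\begin{lemma}\label{lem_exhaustion}
Let $\mathcal L$ be a family of Borel subsets of $\Om$. Assume that for a.e.\ $P\in\Om$ there is $c>0$ such that, for all small $r$, the ball $B(P,r)$ contains some $L\in\mathcal L$ with $|L|\geq cr^n$. Then countably many elements of $\mathcal L$ cover $\Om$ up to a null set.
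\end{lemma}
\begin{proof}
Among the countable unions of elements of $\mathcal L$, choose one of maximal Gaussian measure, say $A$. Then $|L\setminus A|=0$ for every $L\in\mathcal L$. So the assumption fails at every density point of $\Om\setminus A$, and this set must be null.
\end{proof}

\subsection{Pfaffian systems}
\begin{theorem}\label{thm_pfaff}
Let $p>k$. Let $a\in L^p_{\mathrm{loc}}(\Om;\rr^{m\times k})$ be involutive, with $\nabla_za\in L^p_{\mathrm{loc}}$. Then $\Om$ is covered, up to a null set, by countably many laminations, almost every plaque of which is the graph of a solution. In particular, \eqref{eq_system} has a solution for a.e.\ $(x_0,z_0)\in\Om$.

If also $p>m$, and $a$ is represented so that $a(x,\cdot)$ is continuous for a.e.\ $x$, then for a.e.\ $(x_0,z_0)$ any two solutions to \eqref{eq_system} agree near $x_0$.
\end{theorem}
\begin{proof}
Let $P_0=(x_0,z_0)$ be an $L^p$-Lebesgue point of $a$ and of $\nabla_za$, and let $A$ be the Lebesgue value of $a$ at $P_0$. For small $r>0$, define on $Q$
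\begin{equation*}
a^{(r)}(x,z)\coloneqq a\left(x_0+rx,\,z_0+r(z+Ax)\right)-A.
\end{equation*}
The curvature of $a^{(r)}$ is $r$ times that of $a$, composed with the same affine map. So $a^{(r)}$ satisfies (H1), and the corresponding $\eta$ tends to $0$ as $r\searrow0$. The affine map sends graphs of solutions for $a^{(r)}$ to graphs of solutions for $a$. It sends the lamination of Proposition \ref{prop_local} to a lamination of measure at least $r^n/C$, contained in $B(P_0,(4+|A|)r)$. All the claims now follow from Lemma \ref{lem_exhaustion} and \eqref{eq_fubini}.
\end{proof}

\subsection{Distributions}
In the next statement, each lamination is taken in its own system of orthonormal coordinates.
\begin{theorem}\label{thm_main}
Let $p>k$, and let $\Pi$ be an involutive distribution of rank $k$ and class $W^{1,p}$ on $\Om\subseteq\rr^n$.
\begin{enumerate}[(i)]
\item Up to a null set, $\Om$ is covered by countably many laminations, almost every plaque of which is a regular integral manifold and the graph of a map of class $W^{2,p}_{\mathrm{loc}}$. In particular, almost every point lies on such a manifold.
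\item Two regular integral manifolds with a common point coincide near that point.
\item If $p>n-k$, then for a.e.\ $P\in\Om$ any two integral manifolds through $P$ coincide near $P$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $P_0$ be a Lebesgue point of $\Pi$ and of $|\nabla\Pi|^p$. Choose orthonormal coordinates in which $P_0=0$ and $\Pi^*(0)=\Pi_0$. Set
\begin{equation*}
a\coloneqq\Psi(\Pi),\qquad\theta\coloneqq\Theta(\Pi),\qquad X_i\coloneqq\partial_i+a_i\cdot\nabla_z.
\end{equation*}
By \eqref{eq_chart}, the field $X_i$ agrees with the section $\Pi X_i$ on $\{\theta<1\}$. Hence their gradients agree a.e.\ on this set. There, the vector $(0,F_{ij}(a))=[\Pi X_i,\Pi X_j]$ belongs to the graph of $a$, so $F_{ij}(a)=0$.

It follows that $a(r\,\cdot)$ and $\theta(r\,\cdot)$ satisfy (H2) for small $r$, and the corresponding $\eta$ tends to $0$ as $r\searrow0$. We apply Proposition \ref{prop_local} and scale back. This gives a lamination over $U=B^k_r$, of measure at least $r^n/C$ and contained in $B(0,3r)\Subset\Om$. By \eqref{eq_fubini}, almost every plaque is the graph of a map $u$ such that $\mathcal M(\cdot,u)\in L^p(U)$ and
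\begin{equation}\label{eq_plaque}
Du=\Psi(\Pi^*(\cdot,u)),\qquad\Theta(\Pi^*(\cdot,u))\leq\tfrac12\qquad\text{a.e.\ in $U$.}
\end{equation}
In particular, $u$ is $1$-Lipschitz.

We show that such a graph is an integral manifold. Let $P=(x,u(x))$ with $x\in U$, and let $t$ be small. If $|x'-x|<t$, then $B(P,t)\subseteq B((x',u(x')),3t)$. So the average of $|\nabla\Pi|$ on $B(P,t)$ is at most $3^n\mathcal M(x',u(x'))$. Integrating in $x'$ and using the Poincar\'e inequality, we find
\begin{equation*}
\fint_{B(P,t)}\Big|\Pi-\fint_{B(P,t)}\Pi\Big|\leq Ct\fint_{B(P,t)}|\nabla\Pi|\leq Ct^{1-k/p}\|\mathcal M(\cdot,u)\|_{L^p(U)}.
\end{equation*}
The right-hand side is summable over dyadic scales. Hence every point of the graph is a Lebesgue point of $\Pi$. Moreover, if $\Pi^t$ denotes the mollification of $\Pi$ in all variables, then $\Pi^t(\cdot,u)\to\Pi^*(\cdot,u)$ locally uniformly in $U$. Since $|\nabla[\Pi^t(\cdot,u)]|\leq C\mathcal M(\cdot,u)$, the limit is continuous and of class $W^{1,p}_{\mathrm{loc}}$.

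Consequently, $u\in C^1\cap W^{2,p}_{\mathrm{loc}}$, and \eqref{eq_plaque} holds at every point of $U$. By \eqref{eq_chart}, the graph of $u$ is a regular integral manifold. Lemma \ref{lem_exhaustion} now gives (i).

To prove (ii), choose coordinates in which the tangent plane at the common point is $\rr^k\times\{0\}$. Near this point, the two manifolds are graphs of $C^1$ maps $u,u'$ that satisfy \eqref{eq_plaque}. By \eqref{eq_LL},
\begin{equation*}
|D(u-u')|\leq C\left(\mathcal M(\cdot,u)+\mathcal M(\cdot,u')\right)|u-u'|,
\end{equation*}
and Lemma \ref{lem_log} gives $u=u'$.

Finally, let $p>m$, and return to one of the laminations above. The mollifications of $a$ in all variables converge to $a$ in $W^{1,p}_{\mathrm{loc}}$. So, along a subsequence and for a.e.\ $x$, they converge locally uniformly in $z$ to the continuous representative $\tilde a(x,\cdot)$ of $a(x,\cdot)$. For such $x$, we have $\tilde a(x,z)=\Psi(\Pi^*(x,z))$ at every Lebesgue point $(x,z)$ of $\Pi$.

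Suppose that an integral manifold meets a plaque on which \eqref{eq_plaque} holds everywhere. The two have the same tangent plane at the common point. Hence the integral manifold is, near that point, the graph of a $C^1$ map $u'$ with $Du'=\Psi(\Pi^*(\cdot,u'))=\tilde a(\cdot,u')$ a.e. By Proposition \ref{prop_local}(ii), for almost every plaque this forces the two to coincide near the point. This proves (iii).
\end{proof}

\begin{remark}
We do not know whether the condition $p>n-k$ in (iii) is optimal. For trajectories of Sobolev vector fields, almost everywhere uniqueness can fail when the exponent is below the dimension \cite{BCD}.
\end{remark}

\section{Sharpness of the results}\label{sec_examples}
We construct the examples for $m=1$. For larger $m$, it suffices to append zero rows to $a$ and to let it depend only on $(x,z_1)$. In this section $a$ is bounded and continuous, and solutions are of class $C^1$. The integral manifolds of the associated distribution are, locally, exactly the graphs of solutions.

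\subsection{The building block}
\begin{lemma}\label{lem_block}
Let $U\subseteq\rr^k$ be an open ball and let $\sigma>0$. There are a closed ball $V\subseteq U$, a compact set $\Sigma\subseteq V$ lying in a hyperplane, and a continuous map $\alpha:\rr^{k+1}\to\rr^{1\times k}$ supported in $V\times[-\frac25,\frac25]$, such that:
\begin{enumerate}[(i)]
\item $\alpha$ is smooth and involutive outside $\Sigma\times\rr$;
\item $\alpha\in W^{1,q}(\rr^{k+1})$ for every $q<\infty$, $\nabla_x\alpha$ is bounded, and $\|\partial_z\alpha\|_{L^k(\rr^{k+1})}\leq\sigma$;
\item if $\beta$ is continuous and agrees with $\alpha$ on $U\times[-\frac12,\frac12]$, then no solution to $Du=\beta(\cdot,u)$ on $U$ is equal on $U\setminus V$ to a constant in $(-\frac13,\frac13)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $U$ is centered at the origin. Let $V$ be a smaller concentric closed ball. Since points have zero $k$-capacity in $\rr^k$, there is a smooth function $\kappa_0:\rr^k\to[0,1]$, equal to $1$ outside $V$ and to $0$ on some ball $B^k_\rho$, with $\|\nabla\kappa_0\|_{L^k}$ as small as we wish.

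Choose a real function $\chi\in C^\infty_c(B^k_\rho)$ equal to $1$ near the origin, and set
\begin{equation*}
f\coloneqq1-\chi+\chi\,(x_1+\mathrm ix_2),\qquad\Sigma\coloneqq\{f=0\},\qquad\omega\coloneqq\operatorname{Im}\frac{df}f.
\end{equation*}
The set $\Sigma$ is a compact subset of $B^k_\rho\cap\{x_2=0\}$, so $U\setminus\Sigma$ is connected. The form $\omega$ is smooth and closed outside $\Sigma$, and it vanishes outside $B^k_\rho$. It is not exact on $U\setminus\Sigma$: its integral on a small circle about the origin in the $(x_1,x_2)$-plane is $2\pi$.

For $t\in(0,1)$, define
\begin{equation*}
\kappa\coloneqq\kappa_0+t(1-\kappa_0)\frac{|f|^2}{1+|f|^2},\qquad\lambda\coloneqq e^{1-1/\kappa}.
\end{equation*}
The function $\kappa$ is smooth, takes values in $[0,1]$, equals $1$ outside $V$ and vanishes exactly on $\Sigma$. Also, $\kappa\leq t|f|$ on $B^k_\rho$.

Fix a smooth nondecreasing function $g$ with $g(h)=0$ for $|h|\leq\frac13$ and $g(h)=h$ for $|h|\geq\frac25$. Fix a smooth function $W$ which is positive on $(-\frac13,\frac13)$ and zero elsewhere. For $x\notin\Sigma$, the map
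\begin{equation*}
h\mapsto\Phi(x,h)\coloneqq\lambda(x)h+(1-\lambda(x))g(h)
\end{equation*}
is a diffeomorphism of $\rr$, with $\partial_h\Phi\geq\lambda$. We set $\alpha\coloneqq0$ on $\Sigma\times\rr$ and
\begin{equation}\label{eq_alpha}
\alpha(x,\Phi(x,h))\coloneqq(h-g(h))\,d\lambda+\lambda W(h)\,\omega\qquad\text{for $x\notin\Sigma$.}
\end{equation}
This map has the required support. Since $\partial_h\Phi=\lambda$ on the support of $W$, the substitution $u=\Phi(x,h(x))$ transforms the system $Du=\alpha(\cdot,u)$, outside $\Sigma$, into
\begin{equation}\label{eq_holonomy}
dh=W(h)\,\omega.
\end{equation}
This system is involutive because $d\omega=0$, whence (i).

Let $u$ be a solution as in (iii). Follow it along a path in $U\setminus\Sigma$ that starts outside $V$. As long as $|u|<\frac12$, the corresponding $h$ solves \eqref{eq_holonomy} along the path. Since $W(\pm\frac13)=0$, uniqueness for ordinary differential equations keeps $h$ in $(-\frac13,\frac13)$, and then $|u|=\lambda|h|<\frac13$. Thus $h$ solves \eqref{eq_holonomy} and takes values in $(-\frac13,\frac13)$ on all of $U\setminus\Sigma$. But then $\int_0^{h}ds/W(s)$ is a primitive of $\omega$, a contradiction. This proves (iii).

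It remains to prove (ii). Set $\Gamma\coloneqq\kappa^{-2}|\nabla\kappa|+|\omega|$. Differentiating \eqref{eq_alpha} in $h$ and changing variables, we get
\begin{equation}\label{eq_dz}
|\partial_z\alpha|\leq\frac{C_0\lambda\Gamma}{\partial_h\Phi}\leq C_0\Gamma,\qquad\int_\rr|\partial_z\alpha|^q\,dz\leq(C_0\lambda\Gamma)^q\int_{-2/5}^{2/5}(\partial_h\Phi)^{1-q}\,dh\leq C_0^q\lambda\Gamma^q,
\end{equation}
where $C_0$ depends only on $g$ and $W$. With constants $C'$ that may depend on all the choices above, we have $\Gamma+|\nabla\omega|\leq C'\kappa^{-2}$. Differentiating \eqref{eq_alpha} in $x$, we then find
\begin{equation*}
|\alpha|+|\nabla_x\alpha|\leq C'\left(|\nabla\lambda|+\lambda|\omega|+|\nabla^2\lambda|+|\nabla(\lambda\omega)|+|\partial_z\alpha||\nabla\lambda|\right)\leq C'\lambda\kappa^{-4}.
\end{equation*}
For every $l$, the function $\lambda\kappa^{-l}$ is bounded by a constant depending only on $l$, and it tends to $0$ at $\Sigma$. So $\alpha$ is continuous, $\nabla_x\alpha$ is bounded, and $\partial_z\alpha\in L^q$ for every finite $q$. As $\alpha$ is continuous everywhere and smooth outside a hyperplane, it belongs to $W^{1,q}$.

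Finally, \eqref{eq_dz} gives
\begin{equation*}
\int_{\rr^{k+1}}|\partial_z\alpha|^k\leq C_1\int_{\rr^k}\left(|\nabla\kappa|^k+\kappa^k|\omega|^k\right),
\end{equation*}
where $C_1$ depends only on $k$, $g$ and $W$. As $t\searrow0$, we have $\nabla\kappa\to\nabla\kappa_0$ and $\kappa|\omega|\leq t|\nabla f|\to0$ uniformly. It is therefore enough to choose first $\kappa_0$ and then $t$.
\end{proof}

\subsection{Non-integrability results}
\begin{theorem}\label{thm_critical}
Let $2\leq k<n$. There is a continuous involutive distribution of rank $k$ and class $W^{1,k}$ on $\rr^n$ which has no integral manifold.
\end{theorem}
\begin{proof}
Let $\mathbb Y$ be the Banach space of continuous maps $a:\rr^{k+1}\to\rr^{1\times k}$, $1$-periodic in $z$, with finite norm
\begin{equation*}
\|a\|_{\mathbb Y}\coloneqq\sup|a|+\|\nabla a\|_{L^k(\rr^k\times(0,1))}.
\end{equation*}
The involutive elements form a closed subset of $\mathbb Y$. We say that $a$ \emph{blocks} an open ball $U$ if $Du=a(\cdot,u)$ has no solution on $U$.

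Blocking $U$ is an open condition in $\mathbb Y$. Indeed, let $a^l\to a$, and let $u^l$ be solutions for $a^l$ on $U$. They are uniformly Lipschitz, and by periodicity we may take them uniformly bounded. A subsequence converges to a solution for $a$.

Next, every ball $U$ is blocked by an involutive $\beta\in\mathbb Y$ of arbitrarily small norm. To see this, apply Lemma \ref{lem_block} to two disjoint balls contained in $U$, obtaining $\alpha',V',\Sigma'$ and $\alpha'',V'',\Sigma''$. For a positive integer $N$, set
\begin{equation*}
\beta(x,z)\coloneqq\frac1N\sum_{l\in\mathbb Z}\left[\alpha'(x,Nz-l)+\alpha''\left(x,Nz-l-\tfrac12\right)\right].
\end{equation*}
The terms have disjoint supports, so $\beta$ is smooth and involutive outside $(\Sigma'\cup\Sigma'')\times\rr$. By Lemma \ref{lem_block}(ii), $\|\beta\|_{\mathbb Y}\leq3\sigma$ for large $N$. A solution $u$ for $\beta$ on $U$ would equal a constant $c$ on the connected set $U\setminus(V'\cup V'')$. There is $s\in\frac12\mathbb Z$ with $|Nc-s|<\frac13$. Then $Nu-s$ contradicts Lemma \ref{lem_block}(iii), for $\alpha'$ if $s\in\mathbb Z$ and for $\alpha''$ otherwise.

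Call $b\in\mathbb Y$ \emph{admissible} if it is smooth and involutive outside $\Sigma\times\rr$, for some compact null set $\Sigma\subseteq\rr^k$. We claim that, given a ball $U_0$, every admissible $b$ is a limit in $\mathbb Y$ of admissible elements that block $U_0$.

Choose a ball $U\Subset U_0\setminus\Sigma$. By the classical Frobenius theorem and periodicity, there is a smooth function $\Lambda$ on $\overline U\times\rr$ such that $D_x\Lambda=b(\cdot,\Lambda)$, and each $\Lambda(x,\cdot)$ is a diffeomorphism of $\rr$ commuting with integer translations. With $\beta$ as above, set $a\coloneqq b$ outside $U\times\rr$, and
\begin{equation*}
a(x,\Lambda(x,y))\coloneqq b(x,\Lambda(x,y))+\partial_y\Lambda(x,y)\,\beta(x,y)\qquad\text{for $x\in U$.}
\end{equation*}
On $U$, the substitution $u=\Lambda(x,v(x))$ transforms the system for $a$ into the system for $\beta$. Hence $a$ is admissible and blocks $U$, and so it blocks $U_0$. Moreover, $\|a-b\|_{\mathbb Y}\leq C(\Lambda)\|\beta\|_{\mathbb Y}$. This proves the claim.

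Let $U_1,U_2,\dots$ be the balls of $\rr^k$ with rational center and radius. Starting from $b=0$, the claim and openness give nested closed balls $\mathcal B_1\supseteq\mathcal B_2\supseteq\cdots$ in $\mathbb Y$, with admissible centers and positive radii tending to $0$, such that every element of $\mathcal B_j$ blocks $U_j$. Their common point is involutive and blocks every ball.
\end{proof}

\begin{theorem}\label{thm_point}
Let $2\leq k<n$. There is an involutive distribution of rank $k$ on $\rr^n$, of class $W^{1,p}$ for every $p<\infty$ and H\"older continuous of every order below $1$, which has no integral manifold through the origin.
\end{theorem}
\begin{proof}
For $j\geq1$, let $U_j\subseteq\rr^k$ be the ball with center $(2^{-j},0,\dots,0)$ and radius $2^{-j-3}$. These balls have disjoint closures. Let $\alpha^j$ and $V_j$ be given by Lemma \ref{lem_block} for $U_j$, and set
\begin{equation*}
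a(x,z)\coloneqq\sum_{j\geq1}\tau_j\,\alpha^j(x,z/\tau_j).
\end{equation*}
As $\tau_j\searrow0$, the $j$-th term tends to $0$ uniformly and in $W^{1,q}$ for every finite $q$. We choose $\tau_j$ so that its norms in $L^\infty$ and in $W^{1,q}$, $q=1,\dots,j$, are at most $2^{-j}$. Then $a\in W^{1,p}(\rr^{k+1})$ for every finite $p$, and the H\"older continuity follows from Morrey's inequality. The terms have disjoint supports, so $a$ is involutive.

Suppose that $u$ is a solution near the origin with $u(0)=0$. We may assume that it is defined on $U=B^k_r$, where $r=3\cdot2^{-l-1}$ and $l\geq1$. Then $U$ contains $\overline{U_j}$ for $j\geq l$ and misses the other balls. The gradient of $u$ vanishes on the connected open set $U\setminus(\{0\}\cup\bigcup_jV_j)$. By continuity at the origin, $u=0$ on this set. Thus $u/\tau_l$ is a solution for $\alpha^l$ on $U_l$ which vanishes on $U_l\setminus V_l$. This contradicts Lemma \ref{lem_block}(iii).
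\end{proof}

\end{document}
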